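# Antipodal paths in the hypercube: two colour changes for two colours, unboundedly many for three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feder and Subi conjectured that every red–blue edge-colouring of the hypercube $Q_n$ has a path between two antipodal vertices with at most one colour change. Wu and Yang recently settled the case in which antipodal edges have opposite colours, which is Norine's conjecture. For arbitrary colourings the best bound was Hollom's $O(\sqrt n)$. We prove that two colour changes always suffice. We also prove that no constant bound holds for three colours, which answers a question of Hollom in the negative. Finally, we prove the Feder–Subi conjecture itself for two further classes of colourings, including all those in which antipodal edges have equal colours.

## 1. Introduction

We identify the vertices of $Q_n$ with the subsets of $[n]$. The *antipode* of $x$ is $\bar x=[n]\setminus x$. A path is *antipodal* if it joins some vertex to its antipode, and it is a *geodesic* if it uses no direction twice.

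Let $f_r(n)$ be the least $k$ such that every colouring of $E(Q_n)$ with at most $r$ colours has an antipodal path with at most $k$ colour changes. Define $g_r(n)$ in the same way using antipodal geodesics. Then $f_r(n)\le g_r(n)$, and colouring edges by direction shows that $f_r(n)\ge r-1$ for $n\ge r$.

### Previous results

Norine [12] conjectured that if antipodal edges always have opposite colours, then there is a monochromatic antipodal path. Wu and Yang [15] proved this, and Djaljapayan [1] gave a more elementary version of their proof.

For arbitrary colourings, Feder and Subi [6] made the stronger conjecture that $f_2(n)\le1$. Leader and Long [10] conjectured that even $g_2(n)\le 1$. Both statements are known for $n\le7$ [9]. The general upper bounds were as follows.

| Upper bound on $f_2(n)$ and $g_2(n)$ | Source |
|---|---|
| $n/2$ | Feder–Subi [6] for $f_2$, Leader–Long [10] for $g_2$ |
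| $(3/8+o(1))n$ | Dvořák [3] |
| $5n/16+6$ | Kirchweger–Peitl–Subercaseaux–Szeider [9] |
| $(\pi/2+o(1))\sqrt n$ | Hollom [8] |

The order $\sqrt n$ is best possible when the starting vertex is chosen uniformly at random [8]. The theorem of Wu and Yang gives no bound for arbitrary colourings. For more colours, Hollom [8, Section 3] asked whether $g_r(n)\le r-1$ always holds.

### New results

Our main theorem removes the dependence on $n$. Throughout, a monochromatic piece of a path may have length zero.

**Theorem 1.** *For every red–blue colouring of $E(Q_n)$ there are vertices $y$, $u\subseteq y$ and $v\subseteq\bar y$ with*

- *a blue geodesic from $y$ to $u$,*
- *a red path from $u$ to $v$, and*
- *a blue geodesic from $v$ to $\bar y$.*

*In particular, $f_2(n)\le2$ for every $n$.*

The last assertion follows because deleting closed subwalks turns a walk into a path without adding colour changes. We use this fact again without comment.

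With three colours the behaviour is different.

**Theorem 2.** *We have $f_3(9)\ge3$. Moreover, as $n\to\infty$,*
$$
f_3(n)\ge(2-o(1))\sqrt{\frac{\log n}{\log\log n}},
\qquad
g_3(n)\ge(1-o(1))\frac{\log n}{\log\log n}.
$$

So Hollom's question has a negative answer, even if $r-1$ is replaced by any function of $r$ and geodesics are replaced by arbitrary paths. Together, the two theorems give a complete dichotomy.

**Corollary.** *For fixed $r$, the function $f_r(n)$ is bounded in $n$ if and only if $r\le2$.*

We also obtain the conjectured single change for two classes of colourings. A *red component* is a component of the spanning subgraph formed by the red edges, so isolated vertices count. Blue components are defined likewise. The *component graph* [14] is the bipartite graph that joins a red component to a blue component whenever they share a vertex. The *domino* is $K_{3,3}$ with two disjoint edges removed.

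**Theorem 3.** *A red–blue colouring of $E(Q_n)$ has an antipodal path with at most one colour change if either*

*(a) antipodal edges always have the same colour, or*

*(b) its component graph has no induced domino.*

Both parts are sharp, as colourings by direction show. Part (a) is the counterpart of Norine's conjecture for the other symmetry type. Part (b) extends, for the cube, Soltész's result [14] that one change suffices when the component graph has no cycle longer than four.

We do not decide whether $f_2(n)$ equals $1$ or $2$ in general. We also do not improve Hollom's upper bound on $g_2(n)$, because the red path in Theorem 1 need not be a geodesic.

### Method

Theorem 1 comes from a Borsuk–Ulam type theorem about arbitrary vertex labellings. Call a path *descending* if each step removes an element, and *rainbow* if its vertices have distinct labels.

**Theorem 4.** *For every labelling of the vertices of $Q_n$, there are a vertex $y$ and descending rainbow paths, one starting at $y$ and one at $\bar y$, whose last vertices have the same label.*

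Labelling vertices by their monochromatic components was used by Džavoronok [4] and by Wu and Yang [15]. From [15] we also take the idea of summing over the monotone paths of a face, discarding degenerate simplices, and applying a chain-level Borsuk–Ulam lemma. A continuous analogue of the problem is treated in [5].

Wu and Yang follow the labels of a vertex and of its antipode simultaneously along a path. Their argument requires that no edge changes both labels. We instead cut the path in two, reading the labels of the vertices on the first part and those of their antipodes on the second. Summing over the cuts amounts to using Serre's cubical diagonal [13]. The key observation is that the resulting map is exactly equivariant, because complementation reverses inclusion. No hypothesis on the labelling is then needed.

## 2. A coincidence theorem for chain maps

All chain complexes are over $\mathbb F_2$ and lie in nonnegative degrees.

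For a convex polytope $X$, let $C(X)$ be its cellular chain complex. It has the nonempty faces as a basis, and the boundary of a face of positive dimension is the sum of its facets. The augmentation $\varepsilon:C_0(X)\to\mathbb F_2$ sends every vertex to $1$. On tensor products we use
$$
\partial(a\otimes b)=\partial a\otimes b+a\otimes\partial b,
$$
with $\varepsilon(a\otimes b)=\varepsilon(a)\varepsilon(b)$ in degree zero. A chain map is *augmented* if it preserves $\varepsilon$.

Write $C=C([0,1]^n)$. Its basis consists of the intervals $[x,z]$ with $x\subseteq z\subseteq[n]$, and $[x,z]$ has degree $|z\setminus x|$. Writing $x+i=x\cup\{i\}$ and $z-i=z\setminus\{i\}$, we have
$$
\partial[x,z]=\sum_{i\in z\setminus x}\bigl([x+i,z]+[x,z-i]\bigr).
$$
The solid cube is contractible, so
$$
0\to C_n\to\cdots\to C_0\xrightarrow{\ \varepsilon\ }\mathbb F_2\to0
$$
is exact [7, Section 2.2]. The antipode induces the augmented chain involution
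$$
A[x,z]=[\bar z,\bar x].
$$

The next lemma is a chain-level form of Dold's theorem [2] and a special case of [15, Lemma 3.1]. We include the proof.

**Lemma 5.** *Let $D$ be a finite-dimensional chain complex with an augmentation. Let $\tau$ be an augmented chain involution of $D$ that, in each degree, permutes a basis without fixed points. Then there is no augmented chain map $\Theta:C\to D$ with $\Theta A=\tau\Theta$.*

*Proof.* Write $\nu$ for $1+A$ on $C$ and for $1+\tau$ on $D$. Then $\nu^2=0$, $\nu\partial=\partial\nu$ and $\varepsilon\nu=0$. Since $\tau$ pairs up the basis elements, $\ker\nu=\operatorname{im}\nu$ in each degree of $D$.

Let $c_0\in C_0$ be a vertex. By exactness we can choose $c_{i+1}\in C_{i+1}$ with $\partial c_{i+1}=\nu c_i$, successively for all $i\ge0$. Indeed, $\varepsilon\nu c_0=0$, and $\partial\nu c_i=\nu^2c_{i-1}=0$ for $i\ge1$.

Suppose that $\Theta$ exists, and put $d_i=\Theta c_i$. Then $\partial d_{i+1}=\nu d_i$ and $\varepsilon d_0=1$. By downward induction we find $e_i\in D_i$ with
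$$
d_i=\partial e_{i+1}+\nu e_i .
$$
Above the top degree of $D$, take $e_i=0$. If the identity holds in degree $i+1$, then
$$
\nu(d_i+\partial e_{i+1})=\partial(d_{i+1}+\nu e_{i+1})=\partial\partial e_{i+2}=0,
$$
so a suitable $e_i$ exists. In degree zero we obtain $\varepsilon d_0=\varepsilon\partial e_1+\varepsilon\nu e_0=0$, a contradiction. ∎

For augmented chain maps $\alpha:C\to E$ and $\beta:C\to E'$, define
$$
(\alpha*\beta)[x,z]=\sum_{x\subseteq y\subseteq z}\alpha[x,y]\otimes\beta[y,z].
$$

**Lemma 6.** *The map $\alpha*\beta:C\to E\otimes E'$ is an augmented chain map.*

*Proof.* It clearly preserves degrees and the augmentation. With $y$ ranging over $[x,z]$,
$$
\begin{aligned}
\partial(\alpha*\beta)[x,z]
={}&\sum_y\sum_{i\in y\setminus x}\bigl(\alpha[x+i,y]+\alpha[x,y-i]\bigr)\otimes\beta[y,z]\\
&+\sum_y\sum_{i\in z\setminus y}\alpha[x,y]\otimes\bigl(\beta[y+i,z]+\beta[y,z-i]\bigr).
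\end{aligned}
$$
For each edge $\{y,y+i\}$ of the face $[x,z]$, the term $\alpha[x,y]\otimes\beta[y+i,z]$ occurs once in each line. These terms cancel. What remains is
$$
\sum_{i\in z\setminus x}\bigl((\alpha*\beta)[x+i,z]+(\alpha*\beta)[x,z-i]\bigr),
$$
which is $(\alpha*\beta)\partial[x,z]$. ∎

**Proposition 7.** *Let $X$ be a convex polytope and $\varphi:C\to C(X)$ an augmented chain map. Put $\Theta=\varphi*(\varphi A)$, so that*
$$
\Theta[x,z]=\sum_{x\subseteq y\subseteq z}\varphi[x,y]\otimes\varphi[\bar z,\bar y].\tag{1}
$$
*Then there are $x\subseteq z$ and faces $\sigma,\sigma'$ of $X$ with a common vertex such that $\sigma\otimes\sigma'$ has nonzero coefficient in $\Theta[x,z]$. In particular, for some $y\in[x,z]$, the face $\sigma$ occurs in $\varphi[x,y]$ and the face $\sigma'$ occurs in $\varphi[\bar z,\bar y]$.*

*Proof.* By Lemma 6, $\Theta$ is an augmented chain map. Let $\tau$ exchange the two factors of $C(X)\otimes C(X)$. The vertices of $[\bar z,\bar x]$ are exactly the $\bar y$ with $y\in[x,z]$. Hence (1) gives
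$$
\Theta[\bar z,\bar x]=\sum_{x\subseteq y\subseteq z}\varphi[\bar z,\bar y]\otimes\varphi[x,y]=\tau\,\Theta[x,z].
$$
Thus $\Theta A=\tau\Theta$.

Let $D$ be the span of all $\sigma\otimes\sigma'$ with $\sigma$ and $\sigma'$ disjoint. This is the chain complex of the usual deleted product [11]. It is a subcomplex because faces of disjoint faces are disjoint. The involution $\tau$ permutes its basis without fixed points. By Lemma 5, the image of $\Theta$ is not contained in $D$. Two faces that intersect have a common vertex, so the proposition follows. ∎

## 3. Two colour changes suffice

Let $p:V(Q_n)\to K$ be a labelling, with $K$ finite. Let $\Delta_K$ be the simplex with vertex set $K$, and identify its faces with the nonempty subsets of $K$. For $k_0,\dots,k_d\in K$, define $\langle k_0,\dots,k_d\rangle\in C_d(\Delta_K)$ to be the face $\{k_0,\dots,k_d\}$ if the entries are distinct, and $0$ otherwise.

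For $d\ge1$ we have
$$
\partial\langle k_0,\dots,k_d\rangle=\sum_{j=0}^d\langle k_0,\dots,\widehat{k_j},\dots,k_d\rangle,\tag{2}
$$
where the hat denotes omission. This holds even if $k_a=k_b$ for some $a\ne b$. In that case the terms $j=a$ and $j=b$ are equal, and all other terms vanish.

A *monotone path* from $x$ to $z$ is a path $x=x_0\subset x_1\subset\dots\subset x_d=z$ in $Q_n$. Define
$$
\rho_p[x,z]=\sum\langle p(x_0),\dots,p(x_d)\rangle,
$$
where the sum is over all monotone paths from $x$ to $z$. Only rainbow paths contribute.

**Lemma 8.** *The map $\rho_p:C\to C(\Delta_K)$ is an augmented chain map.*

*Proof.* It sends vertices to vertices. For $d\ge1$, apply (2) to each summand of $\rho_p[x,z]$.

For $0<j<d$, exchanging the order of the $j$th and $(j+1)$st steps is a fixed-point-free involution on the monotone paths. It changes only $x_j$, so the terms that omit position $j$ cancel in pairs.

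The terms that omit position $0$ sum to $\sum_{i\in z\setminus x}\rho_p[x+i,z]$. Those that omit position $d$ sum to $\sum_{i\in z\setminus x}\rho_p[x,z-i]$. Hence $\partial\rho_p=\rho_p\partial$. ∎

**Proof of Theorem 4.** Apply Proposition 7 to $\varphi=\rho_p$. We obtain $x\subseteq y\subseteq z$ and sets $S,S'\subseteq K$ with a common element $a$, such that $S$ occurs in $\rho_p[x,y]$ and $S'$ occurs in $\rho_p[\bar z,\bar y]$.

So some rainbow monotone path from $x$ to $y$ has label set $S$, and some rainbow monotone path from $\bar z$ to $\bar y$ has label set $S'$. Follow these paths backwards from $y$ and from $\bar y$, and stop each at its vertex labelled $a$. ∎

**Proof of Theorem 1.** Label each vertex by its red component. An edge whose ends have different labels is blue, so every rainbow path is blue.

Theorem 4 therefore gives blue descending paths from some $y$ to $u\subseteq y$ and from $\bar y$ to $v\subseteq\bar y$, with $u$ and $v$ in the same red component. Descending paths are geodesics, which completes the proof. ∎

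**Proof of Theorem 3(a).** Take $y,u,v$ as in Theorem 1. The antipodal image of the blue path from $\bar y$ to $v$ is a blue path from $y$ to $\bar v$. We can therefore go from $v$ to $u$ in red, and then from $u$ through $y$ to $\bar v$ in blue. ∎

## 4. Using both colours at once

To prove Theorem 3(b), we apply Proposition 7 to a product of two simplices.

**Lemma 9.** *Let $p$ and $q$ be vertex labellings such that no edge of $Q_n$ changes both. Suppose that $S\otimes T$ has nonzero coefficient in $(\rho_p*\rho_q)[x,z]$. Then $(p(z),q(z))\in S\times T$, and every element of $S\times T$ equals $(p(w),q(w))$ for some vertex $w$.*

*Proof.* Put $s=|S|-1$ and $t=|T|-1$. The coefficient counts, modulo two, the monotone paths $x_0,\dots,x_{s+t}$ from $x$ to $z$ for which $p(x_0),\dots,p(x_s)$ enumerates $S$ and $q(x_s),\dots,q(x_{s+t})$ enumerates $T$. On such a path, the first $s$ edges preserve $q$ and the last $t$ edges preserve $p$.

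For a sequence $\gamma$ of pairs, let $N(\gamma)$ be the number of monotone paths from $x$ to $z$ whose sequence of $(p,q)$-labels is $\gamma$. Since the coefficient is nonzero, there are enumerations $a_0,\dots,a_s$ of $S$ and $b_0,\dots,b_t$ of $T$ for which $N$ is odd on
$$
(a_0,b_0),\dots,(a_s,b_0),(a_s,b_1),\dots,(a_s,b_t).
$$
In particular, $(p(z),q(z))=(a_s,b_t)$.

Call a sequence from $(a_0,b_0)$ to $(a_s,b_t)$ a *staircase* if each step increases one of the two indices by one. Suppose that staircases $\gamma$ and $\gamma'$ differ only in position $j$. Their entries in positions $j-1$ and $j+1$ are then $(a_k,b_l)$ and $(a_{k+1},b_{l+1})$ for some $k,l$. No edge changes both labels, so the only possible labels in between are $(a_{k+1},b_l)$ and $(a_k,b_{l+1})$.

Consequently $N(\gamma)+N(\gamma')$ counts all monotone paths from $x$ to $z$ whose labels agree with $\gamma$ outside position $j$. This number is even, by the involution used in Lemma 8.

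Any two staircases are connected by such changes, so $N$ is odd on every staircase. Every element of $S\times T$ lies on a staircase, and hence labels a vertex. ∎

Write $R(y)$ and $B(y)$ for the red and blue components containing $y$.

**Theorem 10.** *For every red–blue colouring of $E(Q_n)$, there are a vertex $y$, a red component $R_0$ and a blue component $B_0$ such that $R_0$ meets $B_0$, $B(y)$ and $B(\bar y)$, and $B_0$ meets $R(y)$ and $R(\bar y)$. In particular, one antipodal pair is joined both by a blue–red–blue path and by a red–blue–red path.*

*Proof.* Let $K$ and $L$ be the sets of red and blue components. No edge changes both of the labellings $R$ and $B$. Apply Proposition 7 to
$$
\varphi=\rho_R*\rho_B:\ C\longrightarrow C(\Delta_K)\otimes C(\Delta_L)=C(\Delta_K\times\Delta_L).
$$
It gives faces $S\times T$ in $\varphi[x,y]$ and $S'\times T'$ in $\varphi[\bar z,\bar y]$ with a common vertex $(R_0,B_0)$.

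By Lemma 9, $R(y)\in S$, $B(y)\in T$, and every member of $S$ meets every member of $T$. The same holds for $\bar y$, $S'$ and $T'$. This gives all the required intersections. ∎

**Proof of Theorem 3(b).** Suppose that no antipodal path has at most one colour change. Take $y,R_0,B_0$ from Theorem 10. Then $R(y)\cap B(\bar y)$ and $R(\bar y)\cap B(y)$ are empty. The intersection pattern, with rows $R_0,R(y),R(\bar y)$ and columns $B_0,B(y),B(\bar y)$, is therefore
$$
\begin{pmatrix}1&1&1\\1&1&0\\1&0&1\end{pmatrix}.
$$
The rows are distinct and so are the columns. Hence the six components are distinct, and they induce a domino. ∎

**Remark.** These tools also recover the theorem of Wu and Yang. Suppose that antipodal edges have opposite colours, and put $p(y)=R(y)$ and $q(y)=R(\bar y)$. No edge changes both labels, and $\rho_pA=\rho_q$. Proposition 7 gives a term $S\otimes T$ of some $(\rho_p*\rho_q)[x,z]$ with $S\cap T\ne\varnothing$. Lemma 9 then gives a vertex $w$ with $R(w)=R(\bar w)$.

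## 5. Three colours

We now prove the three assertions of Theorem 2. In this section a vertex is a $0$–$1$ vector indexed by the directions, and $y(h)$ is its coordinate in direction $h$.

### 5.1. An example in dimension nine

Use the colours $\mathbb Z/3$ and the nine directions $a_i,b_i,c_i$ for $i\in\mathbb Z/3$.

- Every edge in direction $a_i$ has colour $i$.
- Where $y(a_i)=0$, directions $b_i$ and $c_i$ have colours $i+1$ and $i+2$ respectively.
- Where $y(a_i)=1$, these two colours are exchanged.

An antipodal path uses every direction, and hence every colour. Suppose that it has at most two colour changes. Then it consists of exactly one piece of each colour. Let $i$ be the colour of the middle piece.

The coordinate $a_i$ is constant on the first piece and takes the opposite value on the last piece. Of the directions $b_i,c_i$, the one that has the first colour during the first piece is therefore the one that has the last colour during the last piece. The other direction cannot be used in either of these pieces. It never has colour $i$, so it cannot be used in the middle piece. This contradiction proves that $f_3(9)\ge3$.

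### 5.2. Arbitrary paths

**Proposition 11.** *Let $\ell\ge1$ and $M=\binom{\ell+1}{2}$. If $n\ge3^\ell(2\ell+2)^{M+1}$, then $f_3(n)\ge\ell$.*

The idea is to record pairs of pieces of a hypothetical path that are known to be disjoint. For every such record we provide a direction that forces one more pair to be disjoint.

*Proof.* Put $I=\{0,1,\dots,\ell+1\}$.

**A tree of records.** We construct a rooted tree $\mathcal T$ whose nodes are sequences
$$
h=\bigl((s_1,t_1),\dots,(s_m,t_m)\bigr)
$$
of ordered pairs from $I$. In each node, $|s_j-t_j|\ge2$ for all $j$, and the unordered pairs $\{s_j,t_j\}$ are distinct. The root is the empty sequence.

Given a node $h$, let $G_h$ be the complete graph on $I$ with the edges $\{s_j,t_j\}$ removed. It still contains the path $0,1,\dots,\ell+1$. Fix a shortest path $\Pi_h$ from $0$ to $\ell+1$ in $G_h$. The children of $h$ are obtained by appending any ordered pair $(s,t)$ such that $\{s,t\}$ is an edge of $\Pi_h$ and $|s-t|\ge2$.

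Each node has at most $2\ell+2$ children. There are $M$ nonconsecutive pairs in $I$, so the depth is at most $M$. Thus $|\mathcal T|\le(2\ell+2)^{M+1}$.

**The colouring.** Assign a separate direction $(w,h)$ to each word $w\in\{1,2,3\}^\ell$ and each node $h\in\mathcal T$. Colour the edges in any remaining directions arbitrarily.

For $h$ as above, let $h_j$ be its prefix of length $j$. Given a vertex $y$, form a set $J_{w,h}(y)\subseteq I$ as follows. Start with $I$, and for each $j=1,\dots,m$,

- delete $s_j$ if $y(w,h_{j-1})=1$;
- delete $t_j$ if $y(w,h_{j-1})=0$.

The resulting set contains no removed edge, so it is a clique in $G_h$. A shortest path is induced, so this clique contains at most two vertices of $\Pi_h$. Give the edge at $y$ in direction $(w,h)$ the least colour outside
$$
\{\,w_t:\ 1\le t\le\ell,\ \ t\in J_{w,h}(y)\cap V(\Pi_h)\,\}.\tag{3}
$$
Such a colour exists because three are available. The set (3) does not depend on the coordinate $y(w,h)$, so both ends of the edge prescribe the same colour.

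**No antipodal path has few changes.** Suppose that a path from $x$ to $\bar x$ has at most $\ell-1$ colour changes. Write it as a concatenation of monochromatic pieces $P_1,\dots,P_\ell$ with colours $w_1,\dots,w_\ell$, using one-vertex pieces if necessary. Put $P_0=\{x\}$ and $P_{\ell+1}=\{\bar x\}$. Consecutive pieces share a vertex.

Call a node $h$ *valid* if, for every $j$, the coordinate $(w,h_{j-1})$ is $0$ throughout $P_{s_j}$ and $1$ throughout $P_{t_j}$. The root is valid. We show that every valid node has a valid child, which is impossible in a finite tree.

Let $h$ be valid. Then $t\in J_{w,h}(y)$ for every $t\in I$ and every vertex $y$ of $P_t$. Suppose that $t\in V(\Pi_h)$ and $1\le t\le\ell$. By (3), no edge in direction $(w,h)$ at a vertex of $P_t$ has colour $w_t$. Hence the coordinate $(w,h)$ is constant on $P_t$.

This coordinate is also constant on $P_0$ and on $P_{\ell+1}$, where it takes opposite values. So $\Pi_h$ has an edge $\{s,t\}$ such that the coordinate is $0$ throughout $P_s$ and $1$ throughout $P_t$. These two pieces are disjoint, and therefore $|s-t|\ge2$. Appending $(s,t)$ to $h$ gives a valid child. ∎

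The logarithm of the threshold in Proposition 11 is $(\tfrac12+o(1))\ell^2\log\ell$. For fixed $0<c<2$ and large $n$, we may therefore take
$$
\ell=\left\lfloor c\sqrt{\log n/\log\log n}\right\rfloor .
$$
This proves the bound on $f_3(n)$.

### 5.3. Geodesics

**Proposition 12.** *If $k\ge1$ and $n\ge2^kk!$, then $g_3(n)\ge k-1$.*

*Proof.* Take the rooted tree of depth $k$ in which a node of depth $m<k$ has one child for each pair $(i,\delta)\in\{0,\dots,m\}\times\{0,1\}$. Use the nodes of depth less than $k$ as directions. There are $\sum_{m<k}2^mm!\le2^kk!$ of them. Colour the edges in any remaining directions arbitrarily.

For a node $h$, let $U_h$ be its set of proper ancestors. The colour of an edge in direction $h$ will depend only on the coordinates in $U_h$. Consequently each cube $\{0,1\}^{U_h}$ inherits a colouring. Along with the colouring, we recursively define an antipodal geodesic
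$$
\Gamma_h=(v_0,\dots,v_m),\qquad m=|U_h|,
$$
in this cube, on which consecutive edges have different colours. At the root it is a single vertex.

Suppose that $\Gamma_h$ is defined and $m<k$. If the restriction of $y$ to $U_h$ is $v_i$, give the edge at $y$ in direction $h$ the least colour not used by the at most two edges of $\Gamma_h$ at $v_i$. If the restriction is not on $\Gamma_h$, use colour $1$. To the child of $h$ indexed by $(i,\delta)$, assign the geodesic
$$
(v_0,\delta),\dots,(v_i,\delta),(v_i,1-\delta),\dots,(v_m,1-\delta).
$$
Its consecutive edges again have different colours.

Now let $P$ be any antipodal geodesic in $Q_n$. We claim that at every depth there is a node $h$ such that the projection of $P$ to $U_h$, with repetitions suppressed, is $\Gamma_h$. This is clear at the root. Suppose that it holds for $h$ of depth less than $k$. The path $P$ changes coordinate $h$ exactly once, say from $\delta$ to $1-\delta$, while its projection is at $v_i$. The claim then holds for the child $(i,\delta)$.

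At depth $k$, we obtain a subsequence of $k$ edges of $P$ in which consecutive edges have different colours. Thus $P$ has at least $k-1$ colour changes. ∎

Since $\log(2^kk!)=(1+o(1))k\log k$, this proves the bound on $g_3(n)$ and completes the proof of Theorem 2.

## 6. Remaining questions

The Feder–Subi conjecture now asks only whether the constant $2$ in Theorem 1 can be lowered to $1$. Any counterexample must contain the induced domino found in Section 4.

It remains open whether $g_2(n)$ is bounded. In Theorem 1 the sets $u$ and $v$ are disjoint, so the Hamming distances satisfy
$$
d(y,u)+d(u,v)+d(v,\bar y)=n.
$$
Hence there is an antipodal geodesic with at most two changes whenever the red components are isometric subgraphs of $Q_n$.

The true growth rates of $f_3(n)$ and $g_3(n)$ are also open.
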